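\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Decoupling and power-law bounds for the random plane wave]{Decoupling and power-law bounds \\ for the nodal set of the random plane wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nodal set of the random plane wave is conjectured to behave like critical percolation. Little of this picture has been proved, in part because the covariance of the wave decays only like $|x|^{-1/2}$, far too slowly for the existing quasi-independence estimates.

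We prove a decoupling inequality for this nodal set which is uniform in the scale, and which needs neither monotonicity nor a change of level. It shows that the nodal topology in different discs interacts only through the straight lines that join them. We deduce power-law bounds at the critical level. With overwhelming probability, at most $s^{1-\eta}$ nodal lines cross an annulus of size $s$, and the nesting tree of a random spherical harmonic of degree $n$ has diameter at most $n^{1-\eta}$. It follows that nodal lines are polynomially sub-ballistic, and that their half-plane arm probability decays polynomially. The Russo--Seymour--Welsh estimate and the boundedness of the nodal lines remain open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Psi:\R^2\to\R$ be the \emph{random plane wave}, the centred stationary Gaussian field with correlation kernel
\[ \kappa(x)=J_0(|x|)=\frac1{2\pi}\int_0^{2\pi}e^{i x\cdot e(\theta)}\,d\theta, \qquad e(\theta):=(\cos\theta,\sin\theta). \]
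It is a smooth solution of $\Delta\Psi+\Psi=0$, and it is Berry's model \cite{Berry} for high-energy eigenfunctions of chaotic systems. We study its \emph{nodal set} $\N:=\{\Psi=0\}$. The components of $\N$ are the \emph{nodal lines}, and those of $\R^2\setminus\N$ are the \emph{nodal domains}. We write $B(z,r)$ for a closed disc, $B(r):=B(0,r)$, and $kB$ for the concentric dilation of a disc $B$ by the factor $k$.

To illustrate the questions involved, let $X(s)$ be the number of \emph{nodal crossings} of the annulus $\{s\le|x|\le2s\}$. These are the components of the intersection of $\N$ with the annulus which meet both boundary circles. The analogy with percolation predicts that $X(s)$ is of order one. Counting zeros on a circle gives only $\E[X(s)]=O(s)$, which is the order for the wave $\cos x_1$, whose nodal lines are straight. One aim of this paper is to improve this bound by a power of $s$.

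\subsection{Percolation of the nodal set}

Bogomolny and Schmit \cite{BS02,BS07} conjectured that $\N$ lies in the universality class of critical percolation, and simulations support this \cite{BK13}. A first step would be the Russo--Seymour--Welsh (RSW) estimate. For nodal domains this states that, given a smooth bounded domain $D$ with disjoint boundary arcs $\gamma$ and $\gamma'$, there is a path in $s\bar D$ from $s\gamma$ to $s\gamma'$ avoiding $\N$, with probability bounded below as $s\to\infty$.

For fields with $\kappa\ge0$ the theory is well developed. Alexander \cite{Alex} proved that their nodal lines are bounded, and Beffara and Gayet \cite{BG} proved the RSW estimate when $\kappa$ decays quickly. K\"ohler-Schindler and Tassion \cite{KT} later showed that symmetry and positive association suffice for RSW theory.

For the random plane wave, Muirhead, Rivera and Vanneuville \cite{MRV} proved that the critical level is zero. They single out two obstacles to working at the critical level itself: the lack of positive association, and the lack of quasi-independence. We address the second.

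\subsection{Quasi-independence for nodal sets}

A quasi-independence estimate bounds the dependence between nodal events in two regions of size $s$ whose distance is a multiple of $s$, uniformly in $s$. The known estimates require $\kappa(x)=O(|x|^{-\alpha})$ for a large enough $\alpha$. The exponent needed for RSW theory was $\alpha\approx325$ in \cite{BG}. Beliaev and Muirhead \cite{BM} reduced this to $\alpha>16$ by means of sharper discretisation schemes, and it was lowered to $\alpha>4$ in \cite{RV} and to $\alpha>2$ in \cite{MV}. The random plane wave has $\alpha=1/2$.

An estimate in terms of $|\kappa|$ alone is not expected to reach this case, since quasi-independence is conjectured to fail for positive kernels with $\alpha<3/2$ (see \cite{MRV}). The decoupling inequality of Muirhead \cite{Mui} does apply to the random plane wave. However, it concerns increasing events and involves a change of level, so it gives no information at criticality.

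Our approach uses the fact that the wave propagates along straight lines. This has long been associated with the filaments seen in simulations. Gass, Peccati and Stecconi \cite{GPS} recently showed that a white noise on the space of lines governs the large-scale fluctuations of observables dominated by their second Wiener chaos. We use such a noise to represent the whole nodal topology.

\subsection{Main results}

We first give two decoupling results, and then the crossing estimates that we derive from them. Events depending on a parameter $s$ are said to hold \emph{with overwhelming probability} if they fail with probability $O(s^{-A})$ for every $A>0$.

\subsubsection{Topological observables}

The following class is close to the topological events of \cite{BMR}.

\begin{definition}[Topological observable]\label{d:top}
A \textbf{marking} of a disc $B$ is a finite collection $\Gamma$ of points, line segments and circles of radius at least one, all contained in $B$. For $\psi\in C^1(B)$, let $\reg(\psi)$ be the smallest value taken by $|\psi|+|\nabla\psi|$ on $B$, by $|\psi|+|\partial_\tau\psi|$ on the marked curves, and by $|\psi|$ at the marked points. Here $\partial_\tau$ is the tangential derivative. We call $\psi$ \textbf{regular} if $\reg(\psi)>0$.

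A \textbf{topological observable} of $B$, of complexity $|\Gamma|$, is a measurable function on $C^1(B)$ which is locally constant on the set of regular functions. A \textbf{topological event} is an event whose indicator is such an observable.
\end{definition}

Crossings of rectangles, circuits in annuli and nodal domain counts are examples. So is any function of the signs of $\psi$ at finitely many points, and hence any function of the discretised nodal sets of \cite{BM} inside $B$. We abbreviate $F(\Psi|_B)$ to $F$.

\subsubsection{Decoupling along lines}

Our first result says that the dependence within a family of discs is controlled by the number of them that lie on a common line.

\begin{theorem}[Decoupling along lines]\label{t:dec}
For all $A,M\ge1$ there is a $c>0$ such that the following holds. Let $S\ge1$ and $n\le S^M$, and let $B_1,\dots,B_n\subseteq B(S)$ be discs of radius $L\ge S^{2/3}$. Let $F_i$ be a topological observable of $B_i$, of complexity at most $S^M$ and with values in $[0,1]$. Let $m$ be the largest number of the discs $3B_i$ met by a single straight line, and set $\varepsilon:=cS^{-A}$. Then
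\begin{align}
\E\Big[\prod_i F_i\Big]&\le\prod_i\big(\E[F_i^m]+\varepsilon\big)^{1/m}+\varepsilon, \label{e:dec1}\\
\Var\Big(\sum_iF_i\Big)&\le m\sum_i\Var(F_i)+\varepsilon, \label{e:dec2}\\
\P\Big(\sum_i(F_i-\E[F_i])\ge u+\varepsilon\Big)&\le e^{-2u^2/(mn)}+\varepsilon \qquad\text{for all } u>0. \label{e:dec3}
\end{align}
\end{theorem}

For instance, for three discs with $m=2$, topological events satisfy $\P(E_1\cap E_2\cap E_3)\le(\P(E_1)\P(E_2)\P(E_3))^{1/2}$ up to a negligible error. For two discs we have the following.

\begin{theorem}[Quasi-independence at all scales]\label{t:qi}
For every $M\ge1$ there is a $c>0$ such that the following holds. Let $\rho\ge L\ge1$, and let $E$ and $E'$ be topological events of $B(L)$ of complexity at most $M$. Let $E'_\theta$ be the image of $E'$ under translation by $(\rho,0)$ followed by rotation by $\theta$ about the origin. Then
\[ \frac1{2\pi}\int_0^{2\pi}\big|\P(E\cap E'_\theta)-\P(E)\P(E')\big|^2\,d\theta\le c\,\big(L/\rho+\rho^{-1/3}\big). \]
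In particular, if $E$ is invariant under rotations, then for every $\theta$,
\[ \big|\P(E\cap E'_\theta)-\P(E)\P(E')\big|\le c\,(L/\rho)^{1/6}. \]
\end{theorem}

\begin{remark}
The last bound depends only on the ratio $L/\rho$, and it covers arm and circuit events in annuli. It is weaker than the conjectured statement that, for crossing events, the covariance tends to zero as $L\to\infty$ with $L/\rho$ fixed.
\end{remark}

\subsubsection{Crossing estimates}

The main application is a power saving in the number of nodal crossings.

\begin{theorem}[Crossing estimates]\label{t:cross}
There is an $\eta\in(0,1)$ such that:
\begin{enumerate}
\item With overwhelming probability $X(s)\le s^{1-\eta}$. Moreover $\E[X(s)]\le cs^{1-\eta}$ for some $c>0$ and all $s\ge1$.
\item Let $D$ be a smooth bounded domain with disjoint boundary arcs $\gamma$ and $\gamma'$. With overwhelming probability there is a path in $s\bar D$ from $s\gamma$ to $s\gamma'$ which meets $\N$ at most $s^{1-\eta}$ times.
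\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{t:cross} falls short of the RSW estimate, which asks for a path that does not meet $\N$ at all. It also does not show that nodal lines are bounded. The exponent $\eta$ is effective but small. To our knowledge, no bound of this type was known for the random plane wave with any $\eta>0$.
\end{remark}

The method also applies on the sphere. Let $\Psi_n$ be the random spherical harmonic of degree $n$, that is, the rotation-invariant Gaussian element of the $n$-th eigenspace of the Laplacian with unit variance at each point. Its \emph{nesting tree} has the nodal domains as vertices and the nodal lines as edges. For the zonal harmonic of degree $n$ this tree has diameter $n$.

\begin{theorem}[Depth of the nesting tree]\label{t:sphere}
There is an $\eta>0$ such that, with overwhelming probability as $n\to\infty$, the nesting tree of $\Psi_n$ has diameter at most $n^{1-\eta}$.
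\end{theorem}

\subsubsection{The geometry of nodal lines}

Let $H(s)$ be the event that a nodal arc starts from $[0,1]\times\{0\}$, stays in the upper half-plane, and reaches distance $s$ from its starting point. For $x\in\N$, let $\gamma_x$ be the unit-speed motion along $\N$ which starts at $x$ and has $\{\Psi>0\}$ on its left. Let $\E^*$ denote expectation when the starting point is a typical point of $\N$ with respect to length (the Palm measure). Finally, let $N(s)$ be the number of components of $[0,s]^2\setminus\N$. The limit $c_{NS}:=\lim\E[N(s)]/s^2\in(0,\infty)$ is the Nazarov--Sodin constant \cite{NS09,NS16}.

\begin{corollary}\label{c:geom}
With $\eta$ as in Theorem \ref{t:cross}, there are $c>0$ and $\beta\in\R$ such that for all $s,t\ge1$:
\begin{enumerate}
\item $\P(H(s))\le cs^{-\eta}$;
\item $\E^*\big[\max_{u\le t}|\gamma_x(u)-x|\big]\le c\,t^{1/(1+\eta)}$;
\item The mean number per unit area of bounded nodal domains of diameter at least $s$ is at most $cs^{-1-\eta}$, and
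\[ \big|\E[N(s)]-c_{NS}s^2-\beta s\big|\le cs^{1-\eta}. \]
\end{enumerate}
\end{corollary}

\begin{remark}
Each statement is elementary for $\eta=0$. Qualitative control of half-plane arms is obtained in \cite{MRV}, by an argument going back to Harris. Statement (2) is an averaged counterpart of the tortuosity bounds of Aizenman and Burchard \cite{AB}, whose hypotheses are not known for $\Psi$. Statement (3) gives an error term for the two-term fits used in numerical estimates of $c_{NS}$ (see \cite{JS}).
\end{remark}

\section{Overview of proofs and outline of paper}

The proofs rest on three observations.

\begin{enumerate}
\item \textbf{The wave is a function of independent lines.} On $B(S)$ we write $\Psi$ as a superposition of beams of width $\sqrt S$, weighted by a white noise on the space of lines. Beams which miss $3B$ change $\Psi$ on $B$ by less than any power of $S$, and this is too little to change the nodal topology. Finner's inequality then gives Theorem \ref{t:dec}.

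\item \textbf{The cost of an arc concentrates.} Define the cost of travelling between two points to be the least number of times one must cross $\N$. The cost of following a curve is at most a sum of local costs. Along a straight segment we cannot show that this sum concentrates, because all its terms share the same beams. Along a circle we can, because a line meets only $O(\sqrt K)$ of $K$ equally spaced discs.

\item \textbf{A diameter costs no more than a quarter circle.} The nodal domains of a disc form a tree, so the cost satisfies the four-point condition for tree metrics. If the four quarters of a circle have roughly the same cost, this forces the mean cost of a diameter to be at most that of one quarter.
\end{enumerate}

A quarter circle has $\pi/4$ times the length of a diameter. Hence the mean cost per unit length contracts by a fixed factor whenever the scale grows by a fixed factor, and this gives the power saving. Positive association is not used.

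Section \ref{s:gauss} collects the probabilistic estimates, two of which are proved in Appendix \ref{a:gauss}. Section \ref{s:packets} constructs the noise on lines. Section \ref{s:metric}, which is deterministic, introduces the cost, and Section \ref{s:proofs} proves the main results. Constants $c$ may change from line to line. They are absolute unless a dependence is indicated.

\section{Gaussian estimates}\label{s:gauss}

\subsection{Functions of independent variables}

Let $\xi_1,\dots,\xi_N$ be independent random elements. We say that random variables $G_1,\dots,G_n$ have \emph{overlap at most $m$} if each $G_i$ is a function of $(\xi_j)_{j\in I_i}$, and no index $j$ belongs to more than $m$ of the sets $I_i$.

\begin{proposition}[Finner's inequality \cite{Finner}]\label{p:finner}
If $G_1,\dots,G_n\ge0$ have overlap at most $m$, then $\E[\prod_iG_i]\le\prod_i\E[G_i^m]^{1/m}$.
\end{proposition}

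The following consequences are known; see \cite{GLSS} for tail bounds of this type.

\begin{lemma}\label{l:overlap}
Let $G_1,\dots,G_n$ be bounded, with overlap at most $m$. Then $\Var(\sum_iG_i)\le m\sum_i\Var(G_i)$. If each $G_i$ takes values in $[0,1]$, then for $u>0$,
\[ \P\Big(\sum_i(G_i-\E[G_i])\ge u\Big)\le e^{-2u^2/(mn)}. \]
\end{lemma}

\begin{proof}
Let $\bar G_i:=G_i-\E[G_i]$. Proposition \ref{p:finner} gives
\[ \log\E\big[e^{t\sum_i\bar G_i}\big]\le m^{-1}\sum_i\log\E\big[e^{mt\bar G_i}\big]. \]
Comparing the terms of order $t^2$ as $t\to0$ gives the first claim. For the second, Hoeffding's lemma bounds the right-hand side by $nmt^2/8$, and we apply Markov's inequality with $t=4u/(mn)$.
\end{proof}

\subsection{Zeros of the wave}

The next two estimates are standard. The second is a quantitative form of the stability of nodal sets used in \cite{NS09}.

\begin{lemma}[Zeros on a segment]\label{l:zeros}
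For every $p\ge1$ there is a $c_p$ such that the number $Z$ of zeros of $\Psi$ on a segment of length $L\ge1$ satisfies $\|Z\|_p\le c_pL$.
\end{lemma}

\begin{lemma}[Quantitative regularity]\label{l:reg}
Let $S\ge1$, and let $\Gamma$ be a marking of a disc $B\subseteq B(S)$. Then for $\delta\in(0,1]$,
\[ \P(\reg(\Psi)\le\delta)\le c\,(1+|\Gamma|)\,S^2\delta^{1/2}. \]
In particular, $\Psi$ is almost surely regular.
\end{lemma}

\section{Wave packets}\label{s:packets}

In this section we represent $\Psi$ by a white noise on the space of lines. The construction is a continuous version of the wave packet decomposition of Fourier restriction theory (see \cite{Tao}).

Let $\Lambda:=[0,2\pi)\times\R$, with Lebesgue measure. We associate to $(\theta,t)\in\Lambda$ the line
\[ l_{\theta,t}:=\{x:x\cdot e'(\theta)=t\}. \]
Fix $S\ge1$ and put $w:=\sqrt S$. Fix also a smooth real function $a$, supported in $(-1,1)$, with $\int a^2=1$. Define
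\[ g_{\theta,t}(x):=\frac1{2\pi\sqrt w}\int_\R a(u)\exp\big(i\,x\cdot e(\theta+u/w)-itu/w\big)\,du. \]
Each $g_{\theta,t}$ solves the Helmholtz equation.

\begin{lemma}[Properties of the wave packets]\label{l:packets}
For all $x,y\in\R^2$,
\[ \int_\Lambda g_{\theta,t}(x)\overline{g_{\theta,t}(y)}\,d\theta\,dt=J_0(|x-y|). \]
Moreover, for every $A\ge1$ and $x\in B(2S)$,
\begin{equation}\label{e:decay}
|g_{\theta,t}(x)|\le c_A\,w^{-1/2}\big(1+\dist(x,l_{\theta,t})/w\big)^{-A}.
\end{equation}
\end{lemma}

\begin{proof}
Substituting $u=wv$ and applying Plancherel's theorem in $t$,
\[ \int_\R g_{\theta,t}(x)\overline{g_{\theta,t}(y)}\,dt=\frac w{2\pi}\int_\R a(wv)^2e^{i(x-y)\cdot e(\theta+v)}\,dv. \]
Integrating over $\theta$ gives the first claim.

For the second, write
\[ x\cdot e(\theta+u/w)=x\cdot e(\theta)+(u/w)\,x\cdot e'(\theta)+r(u). \]
Then $r(0)=r'(0)=0$, and $|r^{(k)}|\le|x|w^{-k}\le2$ for $k\ge2$. Hence every derivative of $ae^{ir}$ is bounded uniformly in $x$, $\theta$ and $S$. Up to a phase, $2\pi\sqrt w\,g_{\theta,t}(x)$ is the Fourier transform of $ae^{ir}$ at the point $(t-x\cdot e'(\theta))/w$. This point has modulus $\dist(x,l_{\theta,t})/w$, so \eqref{e:decay} follows on integrating by parts.
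\end{proof}

Let $W=(W_1,W_2)$ be a pair of independent real white noises on $\Lambda$. By Lemma \ref{l:packets} we may realise the random plane wave as
\begin{equation}\label{e:rep}
\Psi(x)=\int_\Lambda\operatorname{Re}g_{\theta,t}(x)\,dW_1+\int_\Lambda\operatorname{Im}g_{\theta,t}(x)\,dW_2.
\end{equation}
For a disc $B$, let $\Lambda_B$ be the set of $(\theta,t)$ such that $l_{\theta,t}$ meets $3B$. Let $\Psi_B$ be the field obtained by restricting both integrals in \eqref{e:rep} to $\Lambda_B$. It is a smooth solution of the Helmholtz equation, and a function of $W|_{\Lambda_B}$.

\begin{proposition}[Localisation]\label{p:loc}
Let $B\subseteq B(S)$ be a disc of radius $L\ge S^{2/3}$, and let $F$ be a topological observable of $B$ of complexity at most $S^M$. Then for every $A\ge1$,
\[ \P\big(F(\Psi)\ne F(\Psi_B)\big)\le c_{A,M}\,S^{-A}. \]
\end{proposition}

\begin{proof}
Let $h:=\Psi-\Psi_B$ and $x\in2B\subseteq B(2S)$. Every line that misses $3B$ is at distance at least $L$ from $x$, and $L/w\ge S^{1/6}$. So \eqref{e:decay} gives, for every $k\ge1$,
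\[ \E[h(x)^2]\le c_k\int_L^\infty w^{-1}(1+r/w)^{-2k}\,dr\le c_kS^{(1-2k)/6}. \]
Put $\|h\|_{C^1}:=\sup_B(|h|+|\nabla h|)$. Since $h$ solves the Helmholtz equation and $L\ge1$, interior elliptic estimates give $\|h\|_{C^1}\le c\|h\|_{L^2(2B)}$. Hence $\E[\|h\|_{C^1}^2]\le c_kS^{-k}$ for every $k$.

If $\|h\|_{C^1}<\reg(\Psi)$, then $\Psi-\tau h$ is regular for all $\tau\in[0,1]$. In that case $F$ is constant along this path, and $F(\Psi)=F(\Psi_B)$. By Lemma \ref{l:reg} and Markov's inequality, for $\delta\in(0,1]$,
\[ \P\big(F(\Psi)\ne F(\Psi_B)\big)\le cS^{M+2}\delta^{1/2}+c_k\delta^{-2}S^{-k}. \]
We take $\delta:=S^{-2(A+M+2)}$ and then $k$ large.
\end{proof}

\section{The nodal metric}\label{s:metric}

This section is deterministic. Let $B$ be a disc, and let $\psi\in C^1(B)$ be regular for a marking which contains $\partial B$. The zero set of $\psi$ in $B$ is then a finite union of disjoint simple closed curves and simple arcs with endpoints on $\partial B$. Each of these separates $B$ into two parts.

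Consider the graph whose vertices are the components of $B\cap\{\psi\ne0\}$, and whose edges are the components of $B\cap\{\psi=0\}$. It is connected and every edge disconnects it, so it is a tree. For $x,y\in B$ with $\psi(x)\psi(y)\ne0$, let $d_B(x,y)$ be the distance in this tree between the vertices containing $x$ and $y$.

Equivalently, $d_B(x,y)$ is the least number of times that a path in $B$ from $x$ to $y$ meets $\{\psi=0\}$. Thus $d_B$ satisfies the triangle inequality, and it can only decrease when $B$ is enlarged.

By the implicit function theorem, a small $C^1$ perturbation of $\psi$ moves its zero set by an isotopy of $B$ which fixes $x$ and $y$. Hence $d_B(x,y)$ is a topological observable of $B$, with marking $\{\partial B,x,y\}$. We set it to zero on functions which are not regular.

\subsection{The four-point condition}

We recall the classical inequality for tree metrics \cite{Bun}.

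\begin{lemma}\label{l:four}
For any four points $x_0,\dots,x_3$ of $B\cap\{\psi\ne0\}$, writing $d_{ij}:=d_B(x_i,x_j)$,
\[ d_{02}+d_{13}\le\max\{d_{01}+d_{23},\ d_{12}+d_{30}\}. \]
\end{lemma}

\begin{proof}
Consider the three sums that appear. An edge of the tree which separates one of the points from the other three contributes $1$ to each sum. An edge which splits the points into two pairs contributes $0$ to the sum for that pairing, and $2$ to the other two sums. In a tree, at most one of the three pairings arises from an edge. Hence two of the sums are equal, and the third is no larger.
\end{proof}

\subsection{Inscribed polygons}

For distinct points $x$ and $y$, let $B[x,y]$ be the disc of radius $|x-y|$ centred at their midpoint, and set
\[ Y[x,y]:=d_{B[x,y]}(x,y). \]
Given $R>0$ and an integer $K\ge2$, consider the regular polygon with vertices
\[ z_j:=\tfrac R2\,e\big(\tfrac{\pi j}{2K}\big),\qquad j\in\mathbb Z/4K\mathbb Z. \]
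Its side length is $L=R\sin(\pi/4K)$. Set $B_j:=B[z_j,z_{j+1}]$ and $Y_j:=Y[z_j,z_{j+1}]$.

\begin{lemma}[Geometry of the polygon]\label{l:poly}
We have $R/(2K)\le L\le\pi R/(4K)$, and each $B_j$ lies in $B(R)$. No line meets more than $c\sqrt K$ of the discs $3B_j$.
\end{lemma}

\begin{proof}
The bounds on $L$ are immediate, and $B_j\subseteq B(R/2+L)\subseteq B(R)$. If a line meets $3B_j$, then $z_j$ is within distance $4L$ of it. This confines $\cos(\pi j/2K-\omega)$ to an interval of length $16L/R\le4\pi/K$, where the angle $\omega$ and the interval depend only on the line. So $\pi j/2K$ lies in one of two arcs of length at most $cK^{-1/2}$, and these contain at most $c\sqrt K$ such angles.
\end{proof}

\begin{lemma}[Diameters and quarter circles]\label{l:quarter}
For $1\le i\le4$, let $Q_i:=\sum_{j=(i-1)K}^{iK-1}Y_j$. Then
\[ Y[z_0,z_{2K}]+Y[z_K,z_{3K}]\le\max\{Q_1+Q_3,\ Q_2+Q_4\}. \]
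\end{lemma}

\begin{proof}
Both discs on the left-hand side equal $B(R)$. Since $B_j\subseteq B(R)$, the triangle inequality gives $d_{B(R)}(z_{(i-1)K},z_{iK})\le Q_i$. Now apply Lemma \ref{l:four} with $x_i:=z_{iK}$.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{The decoupling inequalities}

\subsubsection*{Proof of Theorem \ref{t:dec}}
Realise $\Psi$ by \eqref{e:rep}, and let $\tilde F_i:=F_i(\Psi_{B_i})$. The sets $\Lambda_{B_i}$ generate a finite partition of $\Lambda$. The restrictions of $W$ to its atoms are independent, and each atom lies in at most $m$ of the sets. So the variables $\tilde F_i$ have overlap at most $m$. By Proposition \ref{p:finner} and Lemma \ref{l:overlap}, they satisfy \eqref{e:dec1}--\eqref{e:dec3} with $\varepsilon=0$.

By Proposition \ref{p:loc} and a union bound, $\tilde F_i=F_i$ for all $i$ outside an event of probability $\varepsilon'\le c_{A,M}S^{-A-2M}$. Replacing each $\tilde F_i$ by $F_i$ changes each expectation in \eqref{e:dec1} by at most $\varepsilon'$, and changes $\sum_i\E[\tilde F_i]$ by at most $n\varepsilon'$. Since $m\le n$, it changes each side of \eqref{e:dec2} by at most $3n^2\varepsilon'$. As $n\le S^M$, the result follows. \qed

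\subsubsection*{Proof of Theorem \ref{t:qi}}
Let $S:=2\rho$ and $L':=\max\{L,S^{2/3}\}$. It suffices to bound the integral by $c_ML'/\rho$, so we may assume that $\rho\ge100L'$. Fix $\theta$, let $n:=\lceil\rho/L'\rceil$, and for $1\le i\le n$ let $\theta_i:=\theta+2\pi i/n$.

We regard $E$ as a topological event of $B_0:=B(L')$, and $E'_{\theta_i}$ as one of $B_i:=B(\rho e(\theta_i),L')$. Let $\tilde F_0$ and $\tilde F_i$ be their indicators, evaluated on $\Psi_{B_0}$ and $\Psi_{B_i}$ respectively.

Set $Z_i:=\E[\tilde F_i\mid W|_{\Lambda_{B_0}}]$. By independence, $Z_i$ depends only on the noise in $\Lambda_{B_0}\cap\Lambda_{B_i}$. A line which meets both $3B_0$ and $3B_i$ makes an angle of at most $c/n$ with $e(\theta_i)$. So the variables $Z_i$ have overlap at most an absolute constant $m$.

Let $b_i:=\Cov(\tilde F_0,\tilde F_i)=\Cov(\tilde F_0,Z_i)$. By the Cauchy--Schwarz inequality and Lemma \ref{l:overlap},
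\[ \sum_ib_i^2=\Cov\Big(\tilde F_0,\sum_ib_iZ_i\Big)\le\frac12\Big(\frac m4\sum_ib_i^2\Big)^{1/2}. \]
Hence $\sum_ib_i^2\le m/16$. By Proposition \ref{p:loc}, $b_i$ differs from $\P(E\cap E'_{\theta_i})-\P(E)\P(E')$ by at most $c_M/S$. Averaging over $i$ and then over $\theta$ gives the first claim.

If $E$ is invariant under rotations, then the integrand does not depend on $\theta$. The second claim follows because $L/\rho$ and $\rho^{-1/3}$ are both at most $(L/\rho)^{1/3}$. \qed

\subsection{Control of the nodal metric}

We now apply Section \ref{s:metric} to $\Psi$, which is almost surely regular for each marking that we use. The law of $Y[x,y]$ depends only on $L=|x-y|$, and we write $Y(L)$ for a variable with this law. Taking the straight segment as a path, Lemma \ref{l:zeros} gives
\begin{equation}\label{e:trivial}
\|Y(L)\|_p\le c_pL,\qquad L\ge1.
\end{equation}
Define
\[ u(L):=\E[Y(L)]/L,\qquad v(L):=\|Y(L)\|_2/L,\qquad \phi(L):=u(L)+v(L)/20. \]

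\begin{proposition}[Contraction]\label{p:contract}
There are constants $K\ge2$, $R_0$ and $c$ such that, for all $R\ge R_0$ and with $L:=R\sin(\pi/4K)$,
\begin{equation}\label{e:contract}
\phi(R)\le\tfrac9{10}\,\phi(L)+c/L.
\end{equation}
Consequently there is an $\eta_0>0$ such that $\|Y(R)\|_2\le cR^{1-\eta_0}$ for all $R\ge1$.
\end{proposition}

\begin{proof}
For the moment let $K\ge2$ be arbitrary, and let $R$ be so large that $L\ge R^{2/3}\ge K$. The constants in this proof do not depend on $K$.

We first bound the fluctuations of the sums $Q_i$. Let $Y_j^*:=\min\{Y_j,L^2\}$. By \eqref{e:trivial},
\[ \E[(Y_j-Y_j^*)^2]\le\E[Y_j^4]/L^4\le c. \]
Apply \eqref{e:dec2}, with $S=R$ and $A=4$, to the $K$ observables $Y_j^*/L^2$ in one quarter of the polygon. By Lemma \ref{l:poly} we have $m\le c\sqrt K$. So the sum of these $Y_j^*$ has variance at most $cK^{3/2}\|Y(L)\|_2^2+c$. Hence the variable $T:=\sum_{i=1}^4|Q_i-\E[Q_i]|$ satisfies
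\[ \|T\|_2\le cK^{3/4}\|Y(L)\|_2+cK. \]
Since $KL\le\pi R/4$, there is an absolute constant $c_0$ such that
\begin{equation}\label{e:T}
\|T\|_2/R\le c_0K^{-1/4}v(L)+c_0/L.
\end{equation}

Each $Q_i$ has mean $KL\,u(L)\le\frac\pi4R\,u(L)$. So Lemma \ref{l:quarter} gives
\[ Y[z_0,z_{2K}]+Y[z_K,z_{3K}]\le\tfrac\pi2R\,u(L)+T. \]
The two terms on the left are non-negative, and each has the law of $Y(R)$. Taking expectations, and then $L^2$ norms, we obtain
\[ u(R)\le\tfrac\pi4\,u(L)+\|T\|_2/R,\qquad v(R)\le\tfrac\pi2\,u(L)+\|T\|_2/R. \]
Together with \eqref{e:T}, this gives
\[ \phi(R)\le\tfrac{11\pi}{40}\,u(L)+\tfrac{21}{20}c_0K^{-1/4}v(L)+\tfrac{21}{20}c_0/L. \]
Now $11\pi/40<9/10$. Fixing $K$ so large that $21c_0K^{-1/4}\le9/10$ proves \eqref{e:contract}.

Let $\lambda:=\sin(\pi/4K)<1/2$, and let $r\in[R_0,R_0/\lambda]$. By \eqref{e:trivial}, $\phi(r)\le c$. Iterating \eqref{e:contract},
\[ \phi(\lambda^{-k}r)\le(\tfrac9{10})^k\Big(\phi(r)+c\sum_{i\ge0}\lambda^i(\tfrac{10}9)^{i+1}\Big)\le c\,(\tfrac9{10})^k. \]
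The last claim follows with $\eta_0:=\log(10/9)/\log(1/\lambda)$.
\end{proof}

One further application of the decoupling inequality turns this moment bound into a tail bound.

\begin{proposition}[Cost of a circle]\label{p:circle}
Let $K:=\lceil R^{1/4}\rceil$, and let $\Sigma(R):=\sum_jY_j$ be the sum over all sides of the polygon. If $0<\eta_1<\min\{3\eta_0/4,1/64\}$, then $\Sigma(R)\le R^{1-\eta_1}$ with overwhelming probability. The same bound holds for $Y(R)$.
\end{proposition}

\begin{proof}
The side length $L$ is of order $R^{3/4}$, so it exceeds $R^{2/3}$ for large $R$. Let $b:=LR^{1/64}$. By \eqref{e:trivial} and Markov's inequality, with overwhelming probability $Y_j\le b$ for all $j$.

Apply \eqref{e:dec3} to the $n=4K$ observables $\min\{Y_j,b\}/b$, with $S=R$ and with $K^{7/8}$ as the deviation. Since $m\le c\sqrt K$, the exponential term is at most $\exp(-K^{1/4}/c)$. Hence, with overwhelming probability,
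\[ \Sigma(R)\le4K\,\E[Y(L)]+b\,(K^{7/8}+1)\le cR^{1-3\eta_0/4}+cR^{1-1/64}, \]
where we used Proposition \ref{p:contract}. Finally, $Y[z_0,z_{2K}]\le\Sigma(R)$ by the triangle inequality.
\end{proof}

\subsection{The crossing estimates}

\subsubsection*{Proof of Theorem \ref{t:cross}}
Fix $0<\eta<\eta_1$. For (1), take the polygon of Proposition \ref{p:circle} with $R=3s$. For large $s$, every disc $B_j$ lies inside the annulus $\{s<|x|<2s\}$.

Join $z_j$ to $z_{j+1}$ by a path in $B_j$ which meets $\N$ exactly $Y_j$ times. The resulting closed path is homotopic in the annulus to the polygon, so it meets every nodal crossing. Hence $X(s)\le\Sigma(3s)$, and the tail bound follows.

Similarly, $X(s)$ is at most the number of zeros on the boundary of a square which lies in the annulus and surrounds the origin. So $\|X(s)\|_2\le cs$ by Lemma \ref{l:zeros}. The bound on the mean follows from the tail bound and the Cauchy--Schwarz inequality.

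For (2), choose a simple smooth arc which starts outside $\bar D$, enters $D$ through an interior point of $\gamma$, leaves $\bar D$ through an interior point of $\gamma'$, and has no other contact with $\partial D$. Let $p_0,\dots,p_k$ be a fine subdivision of this arc. Join $sp_{i-1}$ to $sp_i$ by a path in $B[sp_{i-1},sp_i]$ which meets $\N$ exactly $Y[sp_{i-1},sp_i]$ times.

If the subdivision is fine enough, independently of $s$, the concatenated path contains a subpath in $s\bar D$ from $s\gamma$ to $s\gamma'$. By Proposition \ref{p:circle}, with overwhelming probability it meets $\N$ at most $c_{D,\gamma,\gamma'}s^{1-\eta_1}\le s^{1-\eta}$ times. \qed

\subsubsection*{Proof of Corollary \ref{c:geom}}
A nodal arc which starts in $B(s)$ and reaches distance $3s$ from its starting point contains one of the $X(s)$ nodal crossings. Disjoint arcs contain distinct crossings. We use this three times.

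(1) Let $k\ge1$ be an integer. Each component of the intersection of $\N$ with the closed upper half-plane has at most two endpoints on the axis. Summing over the $2k$ unit intervals in $[-k,k]$ gives $2k\,\P(H(3k))\le2\,\E[X(k)]$, and the claim follows.

(2) Suppose that $x\in\N\cap B(s)$, and that $\gamma_x$ reaches distance $3s$ from $x$ by time $t$. Then $\gamma_x$ visits the inner endpoint of a nodal crossing by time $t$. So the set of such $x$ has length at most $tX(s)$. The mean length of $\N\cap B(s)$ is a constant multiple of $s^2$. Hence the Palm probability of reaching distance $3s$ by time $t$ is at most $cts^{-1-\eta}$. Integrating over $s\ge t^{1/(1+\eta)}$ gives the claim.

(3) Bounded nodal domains correspond to closed nodal lines, via their outer boundaries. Root each closed line at its lexicographically smallest point. By stationarity, the rooted lines have intensity $dx\otimes\nu$, where $\nu$ is a measure on curves rooted at the origin. Write $\delta$, $h_1$ and $h_2$ for the diameter, width and height of a curve. A line rooted in $B(s)$ with $\delta\ge6s$ contains a crossing. So $\pi s^2\nu(\delta\ge6s)\le\E[X(s)]$, which gives
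\begin{equation}\label{e:tail}
\nu(\delta\ge6s)\le cs^{-1-\eta},\qquad s\ge1.
\end{equation}

Now $N(s)-1$ is the number of closed nodal lines inside the square, plus half the number of zeros on its boundary. So, for some constant $\beta_0$,
\[ \E[N(s)]=1+\beta_0s+\int(s-h_1)_+(s-h_2)_+\,d\nu. \]
By monotone convergence, $\nu$ has total mass $c_{NS}$. With \eqref{e:tail}, this proves the first claim and shows that $\int\delta\,d\nu<\infty$. Moreover,
\[ \big|(s-h_1)_+(s-h_2)_+-s^2+s(h_1+h_2)\big|\le4\min\{\delta^2,s\delta\}. \]
By \eqref{e:tail}, the right-hand side has $\nu$-integral at most $cs^{1-\eta}$. The second claim follows with $\beta:=\beta_0-\int(h_1+h_2)\,d\nu$. \qed

\subsubsection*{Proof of Theorem \ref{t:sphere}}
We place $\Psi_n$ on the sphere of radius $n$, where it has eigenvalue $1+1/n$. We repeat the planar argument with $S=n$, with geodesic discs and segments, and with great circles in place of lines. Lemmas \ref{l:four} and \ref{l:quarter} are unchanged. The remaining ingredients are checked below, with constants independent of $n$.

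\smallskip
\emph{Gaussian estimates.} On a great circle, $\Psi_n$ is a stationary process with unit variance and frequencies in $[-1,1]$. This is all that the proof of Lemma \ref{l:zeros} uses. The vector $(\Psi_n,\nabla\Psi_n)$ at a point has independent coordinates with variances in $[1/2,1]$. By elliptic estimates, the $C^2$ norm of $\Psi_n$ on a unit disc has bounded second moment. So the proof of Lemma \ref{l:reg} also applies.

\smallskip
\emph{Wave packets.} For an orthonormal frame $\sigma=(\sigma_1,\sigma_2,\sigma_3)\in SO(3)$, let $l_\sigma$ be the great circle orthogonal to $\sigma_3$, and let
\[ g_\sigma(x):=\operatorname{Re}\big[(x\cdot\sigma_1+i\,x\cdot\sigma_2)^n\big]/n^n. \]
This is a spherical harmonic of degree $n$, and
\[ |g_\sigma(x)|\le\cos^n\big(\dist(x,l_\sigma)/n\big)\le\exp\big(-\dist(x,l_\sigma)^2/2n\big). \]
Let $W$ be a white noise on $SO(3)$ with respect to Haar probability measure. Then $\int g_\sigma\,dW$ is a rotation-invariant Gaussian element of the eigenspace. The eigenspace is irreducible, so $\alpha_n\int g_\sigma\,dW$ has the law of $\Psi_n$, where
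\[ \alpha_n^{-2}=\tfrac14\int_{-1}^1(1-z^2)^n\,dz\ge n^{-1/2}/c. \]
If $B$ has radius $L\ge n^{2/3}$, the frames whose circle misses $3B$ contribute a field of variance at most $cn^{1/2}e^{-n^{1/3}}$ at each point of $2B$. So Proposition \ref{p:loc} and Theorem \ref{t:dec} hold, with the same proofs.

\smallskip
\emph{Polygons.} Let $R\le n/10$, and place $4K$ equally spaced points $z_j$ on a circle of geodesic radius $R/2$. The side length $L$ lies between the Euclidean chord and the arc of this circle, so $R/(3K)\le L\le\pi R/(4K)$. The discs $B_j$ lie in the concentric disc of radius $R$.

Suppose that a great circle with unit normal $\mathbf n$ meets $3B_j$. Then $|z_j\cdot\mathbf n|\le4L$, and the great circle passes within $2R\le n/5$ of the centre of the polygon. The latter fact implies that, for all $i$,
\[ z_i\cdot\mathbf n=\alpha+\alpha'\cos(\pi i/2K-\omega) \]
for some $\alpha$, $\omega$ and $\alpha'\ge R/3$. As in Lemma \ref{l:poly}, there are at most $c\sqrt K$ such $j$.

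\smallskip
\emph{Conclusion.} With $K$ fixed, \eqref{e:contract} therefore holds whenever $R\le n/10$, $L\ge n^{2/3}$ and $n$ is large. Starting from a scale $R$ of order $n^{3/4}$, it can be iterated at least $(\log n)/c$ times. With \eqref{e:trivial}, this gives $\E[Y(R)]\le cRn^{-\eta_2}$ at such scales, for some $\eta_2>0$. The proof of Proposition \ref{p:circle} now shows that $Y(n/10)\le n^{1-\eta_3}$ with overwhelming probability, for some $\eta_3>0$.

On a closed surface, every nodal domain of an eigenfunction with eigenvalue $\lambda$ contains a disc of radius $c\lambda^{-1/2}$, where $c>0$ depends only on the surface \cite{Man}. So there is a deterministic set of $O(n^2)$ points which meets every nodal domain of $\Psi_n$. Any two of these points are joined by a fixed chain of at most $40$ segments of length $n/10$. By a union bound, with overwhelming probability any two nodal domains are at distance at most $40n^{1-\eta_3}$ in the nesting tree. \qed

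\appendix

\section{Proof of the Gaussian estimates}\label{a:gauss}

\subsection*{Proof of Lemma \ref{l:zeros}}
The restriction $f$ of $\Psi$ to a line is a stationary Gaussian process with unit variance and spectral measure supported in $[-1,1]$. So $\E[f^{(k)}(0)^2]\le1$ for all $k$, and $f$ extends to an entire function. The variable
\[ M:=\sup_{|z|\le2}|f(z)|\le\sum_{k\ge0}2^k|f^{(k)}(0)|/k! \]
satisfies $\|M\|_2\le e^2$. By Jensen's formula, $f$ has at most $\log_2(M/|f(0)|)$ zeros in $[-1,1]$. Since $f(0)$ is a standard Gaussian, this bound has finite moments of all orders. The result follows from stationarity and Minkowski's inequality. \qed

\subsection*{Proof of Lemma \ref{l:reg}}
Let $M$ be the $C^2$ norm of $\Psi$ on $B(S+1)$. Covering this disc by unit discs gives $\E[M^2]\le cS^2$. So $\P(M>\delta^{-1/4})\le cS^2\delta^{1/2}$, and we may work on the event $M\le\delta^{-1/4}$.

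If $|\Psi|+|\nabla\Psi|\le\delta$ at some point of $B$, then $|\Psi|+|\nabla\Psi|\le c\delta$ on the disc of radius $\delta^{5/4}$ about that point. The vector $(\Psi,\nabla\Psi)$ has a bounded density on $\R^3$. So the subset of $B(S+1)$ on which the latter inequality holds has expected area at most $cS^2\delta^3$. By Markov's inequality, this case has probability at most $cS^2\delta^{1/2}$.

Next consider a marked curve, extended by one unit at each end if it is a segment. Its curvature is at most one. So if $|\Psi|+|\partial_\tau\Psi|\le\delta$ at a point of the original curve, then $|\Psi|+|\partial_\tau\Psi|\le c\delta$ on an arc of length $\delta^{5/4}$. The expected length on which this holds is at most $cS\delta^2$. So each marked curve contributes probability at most $cS\delta^{3/4}$.

Finally, each marked point contributes probability at most $\delta$. Summing these bounds proves the lemma. \qed

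\begin{thebibliography}{99}

\bibitem{AB} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.}, 99:419--453, 1999.

\bibitem{Alex} K.S.~Alexander. Boundedness of level lines for two-dimensional random fields. \emph{Ann. Probab.}, 24:1653--1674, 1996.

\bibitem{BG} V.~Beffara and D.~Gayet. Percolation of random nodal lines. \emph{Publ. Math. IH\'ES}, 126:131--176, 2017.

\bibitem{BK13} D.~Beliaev and Z.~Kereta. On the Bogomolny--Schmit conjecture. \emph{J. Phys. A}, 46:455003, 2013.

\bibitem{BM} D.~Beliaev and S.~Muirhead. Discretisation schemes for level sets of planar Gaussian fields. \emph{Comm. Math. Phys.}, 359:869--913, 2018.

\bibitem{BMR} D.~Beliaev, S.~Muirhead and A.~Rivera. A covariance formula for topological events of smooth Gaussian fields. \emph{Ann. Probab.}, 48:2845--2893, 2020.

\bibitem{Berry} M.V.~Berry. Regular and irregular semiclassical wavefunctions. \emph{J. Phys. A}, 10:2083--2091, 1977.

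\bibitem{BS02} E.~Bogomolny and C.~Schmit. Percolation model for nodal domains of chaotic wave functions. \emph{Phys. Rev. Lett.}, 88:114102, 2002.

\bibitem{BS07} E.~Bogomolny and C.~Schmit. Random wavefunctions and percolation. \emph{J. Phys. A}, 40:14033--14043, 2007.

\bibitem{Bun} P.~Buneman. A note on the metric properties of trees. \emph{J. Combin. Theory Ser. B}, 17:48--50, 1974.

\bibitem{Finner} H.~Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.}, 20:1893--1901, 1992.

\bibitem{GPS} L.~Gass, G.~Peccati and M.~Stecconi. Scars in random waves and the FGF$(1/2)$ universality class. arXiv:2606.07842, 2026.

\bibitem{GLSS} D.~Gavinsky, S.~Lovett, M.~Saks and S.~Srinivasan. A tail bound for read-$k$ families of functions. \emph{Random Structures Algorithms}, 47:99--108, 2015.

\bibitem{JS} S.R.~Jain and R.~Samajdar. Nodal portraits of quantum billiards: domains, lines, and statistics. \emph{Rev. Mod. Phys.}, 89:045005, 2017.

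\bibitem{KT} L.~K\"ohler-Schindler and V.~Tassion. Crossing probabilities for planar percolation. \emph{Duke Math. J.}, 172:809--838, 2023.

\bibitem{Man} D.~Mangoubi. On the inner radius of a nodal domain. \emph{Canad. Math. Bull.}, 51:249--260, 2008.

\bibitem{Mui} S.~Muirhead. A sprinkled decoupling inequality for Gaussian processes and applications. \emph{Electron. J. Probab.}, 28, 2023.

\bibitem{MRV} S.~Muirhead, A.~Rivera and H.~Vanneuville, with an appendix by L.~K\"ohler-Schindler. The phase transition for planar Gaussian percolation models without FKG. \emph{Ann. Probab.}, 51:1785--1829, 2023.

\bibitem{MV} S.~Muirhead and H.~Vanneuville. The sharp phase transition for level set percolation of smooth planar Gaussian fields. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 56:1358--1390, 2020.

\bibitem{NS09} F.~Nazarov and M.~Sodin. On the number of nodal domains of random spherical harmonics. \emph{Amer. J. Math.}, 131:1337--1357, 2009.

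\bibitem{NS16} F.~Nazarov and M.~Sodin. Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions. \emph{J. Math. Phys. Anal. Geom.}, 12:205--278, 2016.

\bibitem{RV} A.~Rivera and H.~Vanneuville. Quasi-independence for nodal lines. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 55:1679--1711, 2019.

\bibitem{Tao} T.~Tao. Some recent progress on the restriction conjecture. In \emph{Fourier Analysis and Convexity}, pages 217--243. Birkh\"auser, 2004.

\end{thebibliography}

\end{document}
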